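\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\cP{\mathcal P}
\newcommand\cU{\mathcal U}
\newcommand\cF{\mathcal F}

\begin{document}

\title{Small Sets with Few Unique Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Many arguments about sums of sets of integers begin with the endpoints of the sets. In $\Z_p$ the weakest substitute for an endpoint is a unique sum: an element that can be written as $a+b$, with $a,b\in A$, in exactly one way apart from order. How small can a subset of $\Z_p$ be if it has no unique sum?

We show that the answer is $(\log p)^{2+o(1)}$. This determines the exponent in a problem of Kopparty that appears in Green's list of open problems; the earlier lower bounds were of the form $(\log p)^{1+o(1)}$. In fact, we prove that if both the size of $A$ and the number of its unique sums are at most $c(\log p/\log\log p)^2$, then $A$ is Freiman-isomorphic to a set of integers. The same holds in every abelian group whose non-zero elements have order at least $p$.

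We also disprove a conjecture of Bollob\'as, Leader and Tiba that would have extended the Erd\H{o}s--Heilbronn bound to arbitrary sets of forbidden pairs of given degree.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to find out how large a subset of $\Z_p$ has to be before it can lose its endpoints. We begin with some background.

\vspace{5pt}
If $A$ is a finite set of integers, with least element $a_1$ and greatest element $a_2$, then two translates of $A$ already attain the Cauchy--Davenport bound: $|A+\{a_1,a_2\}|=2|A|-1$. This observation is the starting point of the work of Bollob\'as, Leader and Tiba~\cite{BLT} on large sumsets from few translates, which was continued by Fox, Luo, Pham and Zhou~\cite{FLPZ}. Much of the effort in those papers goes into recovering endpoints in $\Z_p$, where there is no order to supply them.

\vspace{5pt}
The standard way to do this is by rectification. A finite set $A$ in an abelian group is \emph{rectifiable} if there is a map $\phi:A\to\Z$ such that, for all $a,b,c,d\in A$,
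\[
a+b=c+d \quad\text{if and only if}\quad \phi(a)+\phi(b)=\phi(c)+\phi(d).
\]
Such a map is a \emph{Freiman isomorphism} onto its image; it is necessarily injective. Bilu, Lev and Ruzsa~\cite{BLR} showed that the least size of a non-rectifiable subset of $\Z_p$ has order $\log p$, and Lev~\cite{Lev} found the exact threshold. Green and Ruzsa~\cite{GR} showed that much larger sets are rectifiable if they have small doubling.

\vspace{5pt}
Every non-empty rectifiable set has a \emph{unique sum}, that is, an element $s$ for which there is exactly one unordered pair $\{a,b\}$ of elements of $A$ with $a+b=s$. (We allow $a=b$.) Indeed, we may take $s=2a$, where $a$ maximises $\phi$. So a set with no unique sum has lost its endpoints in a very strong sense. In the language of restricted sums, no single pair can be forbidden so as to make $A+A$ smaller.

\vspace{5pt}
We now state our results.

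\subsection{Unique sums in $\Z_p$}
For an odd prime $p$, let $m(p)$ be the least size of a non-empty subset of $\Z_p$ with no unique sum. The problem of estimating $m(p)$ was posed by Kopparty, and is Problem~27 in Green's list~\cite{Green}. Lower bounds of order $\log p$ go back to Straus~\cite{Straus} and to Browkin, Divi\v{s} and Schinzel~\cite{BDS}. Bedert~\cite{Bedert} proved that
\[
\omega(p)\log p\le m(p)\le C(\log p)^2,
\]
where $\omega(p)$ is roughly $\sqrt{\log\log\log p}$. Very recently, Cao and Yuan~\cite{CY} raised the gain over $\log p$ from the third iterated logarithm to the second. To our knowledge, no lower bound of the form $(\log p)^{1+\varepsilon}$ has been proved.

\vspace{5pt}
Our first result shows that Bedert's upper bound has the correct exponent.

\begin{theorem}\label{unique}
There is an absolute constant $c>0$ such that, for every odd prime $p$,
\[
m(p)\ge c\Big(\frac{\log p}{\log\log p}\Big)^2 .
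\]
Consequently $m(p)=(\log p)^{2+o(1)}$.
\end{theorem}

This does not quite give the order of magnitude of $m(p)$: a factor of $(\log\log p)^2$ remains between the two bounds.

\subsection{Rectification in abelian groups}
We shall prove considerably more than the existence of one unique sum. Write $u(A)$ for the number of unique sums of $A$. It turns out that a small set with few unique sums is rectifiable, so that it has genuine endpoints. This is our main result.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that the following holds. Let $p\ge3$, and let $G$ be an abelian group in which every non-zero element has order at least $p$. If $A$ is a finite subset of $G$ with
\[
|A|+u(A)\le c\Big(\frac{\log p}{\log\log p}\Big)^2,
\]
then $A$ is rectifiable.
\end{theorem}

No assumption is made on the doubling of $A$. Apart from the factor $(\log\log p)^2$, neither the bound on $|A|$ nor the bound on $u(A)$ can be relaxed. Bedert's sets have $u(A)=0$ and $|A|=O((\log p)^2)$, while the non-rectifiable sets of~\cite{BLR} have $|A|=O(\log p)$ and hence $u(A)=O((\log p)^2)$.

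\vspace{5pt}
Allowing some unique sums is useful when cancellation is only partial. Here is one example. (In characteristic $2$ there can be idempotents with only about $\log_2p$ terms.)

\begin{corollary}\label{idem}
There is an absolute constant $c>0$ such that the following holds. Let $p$ be an odd prime, and let $K$ be a field of characteristic other than $2$. Then every idempotent of the group algebra $K[\Z_p]$, other than $0$ and $1$, has at least $c(\log p/\log\log p)^2$ non-zero coefficients.
\end{corollary}

\subsection{Restricted Sums}
Endpoints also govern restricted sums. Given a set $\cF\subset A\times A$ of forbidden pairs and a set $B\subset A$, write
\[
A+_{\cF}B=\{a+b:\ a\in A,\ b\in B,\ (a,b)\notin\cF\}.
\]
The \emph{degree} of $\cF$ is the maximum, over $b\in A$, of the number of $a\in A$ with $(a,b)\in\cF$. If $A$ is a rectifiable set of size $n$ and $\cF$ has degree at most $d$, then taking $B$ to consist of the two endpoints gives
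\begin{equation}\label{EH}
|A+_{\cF}B|\ge 2n-2d-1 .
\end{equation}
In particular, this holds for all the sets in Theorem~\ref{main}.

\vspace{5pt}
Bollob\'as, Leader and Tiba~\cite{BLT} proved that if $A\subset\Z_p$ has size $n<(1-\beta)p/2$, with $\beta>0$ fixed and $n$ large, and $d=o(n)$, then \eqref{EH} holds for some $B$ of bounded size. This extends the Erd\H{o}s--Heilbronn bound, proved by Dias da Silva and Hamidoune~\cite{DH}, in that range. Their Conjecture~3 asserts that no condition on $d$ is needed, and they single out $d=\lfloor n/2\rfloor$ as a case of special interest. Ouyang~\cite{Ouyang} gave counterexamples to analogous statements for two different sets, and for sets of size greater than $p/2$.

\vspace{5pt}
We show that the conjecture itself is false, even if we may take $B=A$. It fails for very sparse sets.

\begin{theorem}\label{sparse}
For every sufficiently large prime $p$ there are a set $A\subset\Z_p$, of size $n$ with $\sqrt p\le n\le9\sqrt p$, and a symmetric set $\cF\subset A\times A$ of degree at most $d=n-3$, such that $|A+_{\cF}A|\le 2n-2d-2$.
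\end{theorem}

(The value $d=n-3$ is listed in~\cite{BLT} among the easy cases of the conjecture, so that remark needs correcting.) The conjecture also fails, by a linear amount, for every fixed ratio $d/n$, including $1/2$.

\begin{theorem}\label{dense}
For every $0<\lambda<1$ there is a $\beta>0$ such that the following holds. For every sufficiently large prime $p$ there are a set $A\subset\Z_p$, of size $n$ with $p/4\le n<(1-\beta)p/2$, and a symmetric set $\cF\subset A\times A$ of degree at most $d=\lfloor\lambda n\rfloor$, such that
\[
|A+_{\cF}A|\le 2n-2d-(1-\lambda)\beta p/2 .
\]
\end{theorem}

\subsection{Structure}
The paper is organised as follows. Section~2 contains three standard lemmas. In Section~3 we prove a result about merging the parts of a partition, which is the heart of the matter. In Section~4 we iterate it to obtain Theorems~\ref{main} and~\ref{unique}, and in Section~5 we deduce Corollary~\ref{idem}. Section~6, which may be read on its own, contains the proofs of Theorems~\ref{sparse} and~\ref{dense}. Section~7 lists some open problems.

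\subsection{Notation}
Logarithms are natural. In Sections~2 to~4 we fix an integer $p\ge3$ and an abelian group $G$ in which every non-zero element has order at least $p$; infinite order is allowed.

\vspace{5pt}
For a finite set $E\subset G$ and an element $g\in G$, we write $\|g\|_E$ for the least number of terms from $E\cup(-E)$, repetitions allowed, whose sum is $g$. Thus $\|0\|_E=0$, and $\|g\|_E=\infty$ if $E$ does not generate $g$. This function is symmetric, satisfies the triangle inequality, and can only decrease when $E$ is enlarged. The \emph{$E$-diameter} of a non-empty finite set $X$ is the maximum of $\|x-x'\|_E$ over $x,x'\in X$. We refer to the elements of $E$ as \emph{generators}.

\section{Prerequisites}

The only result that we quote without proof is the upper bound of Bedert~\cite{Bedert}. It is needed only for the last sentence of Theorem~\ref{unique}.

\begin{theorem}\label{upper}
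There is an absolute constant $C$ such that, for every odd prime $p$, some non-empty subset of $\Z_p$ of size at most $C(\log p)^2$ has no unique sum.
\end{theorem}

We need a form of the classical rectification principle (compare~\cite{BLR,BDS,Lev}). Since we apply it to sets that are much larger than their sets of generators, we include the proof.

\begin{lemma}\label{rect}
Let $E$ and $X$ be finite subsets of $G$, and let $H\ge1$. Suppose that $\|x\|_E\le H$ for all $x\in X$, and that $(4H)^{|E|}<p$. Then $X$ is rectifiable.
\end{lemma}

\begin{proof}
Let $s=|E|$, and let $\pi:\Z^s\to G$ be the homomorphism taking the standard basis to the elements of $E$. For each $x\in X$ choose $v_x\in\Z^s$, of $\ell^1$-norm at most $H$, with $\pi(v_x)=x$. Let $R$ be the finite set of all vectors $v_a+v_b-v_c-v_d$ with $a,b,c,d\in X$, and let $W$ be the rational span of $R\cap\ker\pi$.

Choose a basis $w_1,\dots,w_r$ of $W$ from $R\cap\ker\pi$, and a non-zero $r\times r$ minor $\Delta$ of the matrix with these rows. (If $r=0$, take $\Delta=1$.) Each row has $\ell^1$-norm at most $4H$, so $|\Delta|\le(4H)^r<p$. If $w\in W\cap\Z^s$ then, by Cramer's rule, $\Delta w$ is an integer combination of the $w_i$. Hence $\Delta\pi(w)=0$, and so $\pi(w)=0$ by our assumption on $G$. Thus a vector of $R$ lies in $W$ if and only if it lies in $\ker\pi$.

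Now take a linear form $\psi$, with integer coefficients, that vanishes on $W$ but at no point of the finite set $R\setminus W$. The map $\phi(x)=\psi(v_x)$ has the required property.
\end{proof}

The next consequence says that any two small sets have compatible endpoints. Unique sums of two small sets are also used in this way in~\cite{Bedert}.

\begin{lemma}\label{ends}
Let $X$ and $Y$ be non-empty subsets of $G$ with $4^{|X|+|Y|}<p$. Then there are $x\in X$ and $y\in Y$ such that the only solution of $a+b=x+y$ with $a\in X$ and $b\in Y$ is $a=x$, $b=y$.
\end{lemma}

\begin{proof}
By Lemma~\ref{rect}, with $E=X\cup Y$ and $H=1$, there is a Freiman isomorphism $\phi$ from $X\cup Y$ to a set of integers. Let $x$ maximise $\phi$ on $X$, and let $y$ maximise $\phi$ on $Y$.
\end{proof}

Finally, we record a simple fact about graphs.

\begin{lemma}\label{stars}
The non-isolated vertices of a finite graph can be partitioned into the vertex sets of stars of the graph, each with at least two vertices.
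\end{lemma}

\begin{proof}
Take a minimal set of edges covering all the non-isolated vertices. By minimality, each of these edges has an end that lies on no other edge of the set. Hence the components that they form are stars.
\end{proof}

\section{Merging the Parts of a Partition}

Our aim in this section is to prove the following result. It says that, at the cost of $O(\sqrt N)$ new generators, we can reduce the number $N$ of parts in a partition of $A$ by a constant factor, while increasing their diameters by only a constant factor.

\begin{theorem}\label{merge}
Let $A$ be a non-empty subset of $G$ of size $n$, where $16^{\sqrt n}<p$, and let $m=n+u(A)$. Let $E\subset G$ be finite, and suppose that $A$ is partitioned into $N\ge100\sqrt m$ parts, each of $E$-diameter at most $H$. Then there are a set $E'\supset E$ with
\[
|E'|\le|E|+400\sqrt N
\]
and a partition of $A$ into at most $(1-1/400)N$ parts, each of $E'$-diameter at most $10H+4$.
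\end{theorem}

Before giving the proof, let us describe the idea, pretending that the parts are single points and that there is no unique sum. Any two points $X$ and $Y$ then satisfy a relation $X+Y=P+Q$ with two other points. Fix $X$, and look at how $P$ varies with $Y$.

If the same $P$ occurs for $\sqrt N$ values of $Y$, then the difference $X-P=Q-Y$ is popular. Making it a generator brings $\sqrt N$ points close to other points, at a cost of just one. If this never happens, then the pairs $(Y,P)$ are well spread. We then make about $\sqrt N$ random points into generators. With probability bounded away from zero these include both members of some pair $(Y,P)$, and then $X$ is close to $Q$, since $X-Q=P-Y$. Either way, $O(\sqrt N)$ generators deal with a positive proportion of the points.

When the parts are not single points, the danger is that the second representation of a sum from $X+Y$ also lies in $X\times Y$, and so tells us nothing. We avoid this by using the endpoints of $X$ and $Y$.

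\vspace{5pt}
The random step, and the idea of contracting and repeating, are familiar from lower bounds for locally decodable codes: see Katz and Trevisan~\cite{KT} and Woodruff~\cite{Woodruff}. There the relations are assumed to be well spread, whereas here they may be arbitrarily concentrated.

\begin{proof}[Proof of Theorem~\ref{merge}]
Let $\cP$ be the given partition, and choose a representative $r_X\in X$ for each $X\in\cP$. For a finite set $F\supset E$, let $\Gamma(F)$ be the graph on $\cP$ in which distinct parts $X$ and $Y$ are adjacent when
\[
\|r_X-r_Y\|_F\le4H+2 .
\]
Enlarging $F$ can only add edges.

\vspace{5pt}
It is enough to find $E'\supset E$, with $|E'|\le|E|+400\sqrt N$, such that $\Gamma(E')$ has at least $N/200$ non-isolated vertices. Indeed, we then partition these vertices into stars by Lemma~\ref{stars}, and replace the parts in each star by their union. This reduces the number of parts by at least $N/400$, and each new part has $E'$-diameter at most $H+2(4H+2)+H=10H+4$.

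\vspace{5pt}
We start with a greedy step. Beginning with $E$, we add elements of $G$ one at a time, for as long as there is an element whose addition increases the number of non-isolated vertices by at least $\sqrt N$. This stops after at most $\sqrt N$ additions, at a set $E_1$. We may assume that $\Gamma(E_1)$ has fewer than $N/4$ non-isolated vertices, as otherwise we can take $E'=E_1$.

Let $\cU$ be the set of parts that are isolated in $\Gamma(E_1)$ and have at most $\sqrt n$ elements. Fewer than $\sqrt n\le N/2$ parts have more than $\sqrt n$ elements, so
\begin{equation}\label{Usize}
|\cU|\ge N/4 .
\end{equation}

For each unordered pair $\{X,Y\}$ of distinct members of $\cU$ we have $4^{|X|+|Y|}\le16^{\sqrt n}<p$, so we may fix $x\in X$ and $y\in Y$ as in Lemma~\ref{ends}. Call the pair \emph{bad} if $x+y$ is a unique sum of $A$, and \emph{good} otherwise. A unique sum determines $\{x,y\}$, and hence $\{X,Y\}$. So the number of bad pairs is at most $u(A)\le N^2/10^4$.

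For each good pair, fix $a,b\in A$ with $a+b=x+y$ and $\{a,b\}\ne\{x,y\}$. Let $P=P(X,Y)$ and $Q=Q(X,Y)$ be the parts containing $a$ and $b$ respectively; these may be equal, and need not belong to $\cU$. Since every part has $E$-diameter at most $H$,
\begin{equation}\label{relation}
\|r_X+r_Y-r_P-r_Q\|_E\le4H .
\end{equation}

We divide the rest of the proof into three claims.

\vspace{7pt}
\noindent{\bf Claim A.} {\em For every good pair $\{X,Y\}$, neither $P$ nor $Q$ is equal to $X$ or $Y$.}

\vspace{3pt}
\noindent{\em Proof of Claim A.}
By symmetry, it suffices to rule out $P=X$. In that case \eqref{relation} gives $\|r_Y-r_Q\|_E\le4H$. As $Y$ is isolated in $\Gamma(E_1)$, we must have $Q=Y$. But then $a\in X$ and $b\in Y$, so that $a=x$ and $b=y$ by the choice of $x$ and $y$. This is a contradiction. \hfill$\square$

\vspace{7pt}
For $X\in\cU$ and $P\in\cP$, let $S(X,P)$ be the set of $Y\in\cU\setminus\{X\}$ such that $\{X,Y\}$ is good and $P(X,Y)=P$. For fixed $X$, these sets are disjoint.

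\vspace{7pt}
\noindent{\bf Claim B.} {\em For all $X\in\cU$ and $P\in\cP$ we have $|S(X,P)|<\sqrt N$.}

\vspace{3pt}
\noindent{\em Proof of Claim B.}
Let $F=E_1\cup\{r_X-r_P\}$. If $Y\in S(X,P)$ and $Q=Q(X,Y)$, then $\|r_Y-r_Q\|_F\le4H+1$ by \eqref{relation}, and $Q\ne Y$ by Claim~A. So every member of $S(X,P)$ is isolated in $\Gamma(E_1)$ but not in $\Gamma(F)$. Since the greedy step stopped at $E_1$, there are fewer than $\sqrt N$ of them. \hfill$\square$

\vspace{7pt}
We now turn to the random step. Put $q=1/\sqrt N$. Let $\mathcal R_1$ and $\mathcal R_2$ be independent random subsets of $\cP$, each containing every part independently with probability $q$, and set
\[
E'=E_1\cup\{r_Z:\ Z\in\mathcal R_1\cup\mathcal R_2\}.
\]
Call $X\in\cU$ \emph{typical} if it lies in at most $N/20$ bad pairs. At most $2(N^2/10^4)/(N/20)=N/250$ members of $\cU$ are not typical, so by \eqref{Usize} there are at least $N/5$ typical parts.

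\vspace{7pt}
\noindent{\bf Claim C.} {\em Each typical part is non-isolated in $\Gamma(E')$ with probability at least $1/13$.}

\vspace{3pt}
\noindent{\em Proof of Claim C.}
Fix a typical part $X$, and write $s_P=|S(X,P)|$. By \eqref{Usize}, and since $N\ge100$,
\[
\sum_{P\in\cP}s_P\ge\frac N4-1-\frac N{20}\ge\frac N6 .
\]
Let $\mathcal E_P$ be the event that $P\in\mathcal R_1$ and $S(X,P)$ meets $\mathcal R_2$. Suppose that this occurs, with $Y\in S(X,P)\cap\mathcal R_2$, and let $Q=Q(X,Y)$. Both $r_P$ and $r_Y$ belong to $E'$, so \eqref{relation} gives $\|r_X-r_Q\|_{E'}\le4H+2$. As $Q\ne X$ by Claim~A, the part $X$ is not isolated in $\Gamma(E')$.

The events $\mathcal E_P$ are independent, because the sets $S(X,P)$ are disjoint. Also $qs_P<1$ by Claim~B, so
\[
\mathbb P(\mathcal E_P)=q\big(1-(1-q)^{s_P}\big)\ge q\big(1-e^{-qs_P}\big)\ge\frac{q^2s_P}2=\frac{s_P}{2N}.
\]
Therefore at least one of these events occurs with probability at least $1-e^{-1/12}\ge1/13$. \hfill$\square$

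\vspace{7pt}
To finish, let $\Lambda$ be the number of non-isolated vertices of $\Gamma(E')$, and let $\Theta=|\mathcal R_1|+|\mathcal R_2|$. Then $\E\Theta=2\sqrt N$, while $\E\Lambda\ge N/65$ by Claim~C. Hence
\[
\E\Big(\Lambda-\frac{\sqrt N}{200}\,\Theta\Big)\ge\frac N{65}-\frac N{100}\ge\frac N{200}.
\]
Fix an outcome with $\Lambda\ge N/200+\Theta\sqrt N/200$. Then $\Lambda\ge N/200$, and $\Theta\le200\sqrt N$ because $\Lambda\le N$. So $|E'|\le|E|+201\sqrt N$, and $E'$ is as required.
\end{proof}

It is worth pointing out where we used the fact that the two summands are the same set. Claim~B moves $Y$ to $Q$, while Claim~C moves $X$ to the same part $Q$. For a sum of two different sets, only one of these moves would stay within its own set. Some such feature is essential, since Straus~\cite{Straus} constructed subsets of $\Z_p$ of size $O(\log p)$ with no unique \emph{difference}.

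\section{Proof of Theorems~\ref{main} and~\ref{unique}}

We now apply Theorem~\ref{merge} repeatedly, starting from the partition into single points. The numbers of new generators decrease geometrically, so that only $O(\sqrt m)$ are used in all. It is convenient to prove Theorem~\ref{main} in the following form.

\vspace{7pt}
\noindent{\bf Theorem $2'$.} {\em There is an absolute constant $C$ such that, if $A$ is a finite subset of $G$ that is not rectifiable, and $m=|A|+u(A)$, then $\log p\le C\sqrt m\log m$.}

\begin{proof}
Let $n=|A|$, and note that $m\ge n\ge2$. If $16^{\sqrt n}\ge p$ there is nothing to prove, so we assume that $16^{\sqrt n}<p$.

Let $E_0$ be empty, and let $\cP_0$ be the partition of $A$ into single points. Suppose that we have a set $E_j$ and a partition $\cP_j$ of $A$ into $N_j$ parts, each of $E_j$-diameter at most $10^j-1$. If $N_j<100\sqrt m$, we stop. Otherwise Theorem~\ref{merge} gives a set $E_{j+1}$ and a partition $\cP_{j+1}$ with
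\[
|E_{j+1}|\le|E_j|+400\sqrt{N_j}\qquad\text{and}\qquad N_{j+1}\le e^{-1/400}N_j ,
\]
whose parts have $E_{j+1}$-diameter at most $10(10^j-1)+4\le10^{j+1}-1$.

Since $1\le N_j\le ne^{-j/400}$, the process stops at some step $J\le400\log n$. Let $E$ consist of $E_J$ together with one element from each part of $\cP_J$. Then
\[
|E|\le400\sqrt n\sum_{j\ge0}e^{-j/800}+100\sqrt m\le10^6\sqrt m ,
\]
and $\|a\|_E\le10^J$ for every $a\in A$. As $A$ is not rectifiable, Lemma~\ref{rect} tells us that $p\le(4\cdot10^J)^{|E|}$. Thus
\[
\log p\le10^6\sqrt m\,\big(\log4+400\log10\cdot\log n\big)\le C\sqrt m\log m
\]
for an absolute constant $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $A$ is not rectifiable, and let $m=|A|+u(A)$. If $m\le(\log p)^2$, then $\log m\le2\log\log p$, and Theorem~$2'$ gives
\[
m\ge\frac1{4C^2}\Big(\frac{\log p}{\log\log p}\Big)^2 .
\]
If $m>(\log p)^2$, then the same inequality holds with $(\log\log3)^2$ in place of $1/4C^2$. So any positive $c$ smaller than both of these constants will do.
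\end{proof}

\begin{proof}[Proof of Theorem~\ref{unique}]
A non-empty set $A\subset\Z_p$ with no unique sum is not rectifiable, and has $u(A)=0$. So the lower bound follows from Theorem~\ref{main}. Together with Theorem~\ref{upper}, it gives $m(p)=(\log p)^{2+o(1)}$.
\end{proof}

\section{Applications -- Idempotents}

The support of an idempotent may well have unique sums, but it cannot have many. This is all that Theorem~\ref{main} requires.

\begin{proof}[Proof of Corollary~\ref{idem}]
Let $e=\sum_{a\in S}e_ax^a$ be an idempotent other than $0$ and $1$, where $S\subset\Z_p$ and all the $e_a$ are non-zero. Then $S$ contains a non-zero element. If $a+b$ is a unique sum of $S$, then the coefficient of $x^{a+b}$ in $e^2$ is $2e_ae_b$ or $e_a^2$, which is non-zero. Hence every unique sum of $S$ belongs to $S$.

Put $A=S\cup\{0\}$. A unique sum of $A$ either has $0$ as a summand or is a unique sum of $S$. So all the unique sums of $A$ lie in $A$, and
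\[
|A|+u(A)\le2|A|\le4|S| .
\]
By Theorem~\ref{main}, it remains only to show that $A$ is not rectifiable.

Suppose that $\phi$ is a Freiman isomorphism from $A$ to a set of integers; we may assume that $\phi(0)=0$. Choose $a\in S$ to maximise $|\phi(a)|$, so that $\phi(a)\ne0$. Then $2a$ is a unique sum of $S$, and therefore $2a\in S$. But now $2a+0=a+a$ gives $\phi(2a)=2\phi(a)$, contradicting the choice of $a$.
\end{proof}

\section{Restricted Sums}

The proofs of Theorems~\ref{sparse} and~\ref{dense} rest on the same observation. Suppose that $A$ has size $n$, and that $Z$ is a set with
\begin{equation}\label{majority}
|Z\cap(A+b)|\ge n-d\qquad\text{for every }b\in A .
\end{equation}
Let $\cF$ consist of the pairs $(a,b)\in A\times A$ with $a+b\notin Z$. Then $\cF$ is symmetric and has degree at most $d$, and $A+_{\cF}A\subset Z$. So we need a set $Z$ satisfying \eqref{majority} with $|Z|\le2(n-d)-2$. Roughly speaking, every translate $A+b$ has to contain a clear majority of $Z$. In the integers the two extreme translates make this impossible.

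\vspace{5pt}
For the first example, we think of $\Z_p$ as a square grid on a torus, with steps $1$ and $q\approx\sqrt p$. The set $A$ is the union of a horizontal strip and a vertical strip, arranged so that the ends of each are buried in the other.

\begin{proof}[Proof of Theorem~\ref{sparse}]
Let $q=\lfloor\sqrt p\rfloor$, and let $M$ be a nearest integer to $p/q$, so that $|Mq-p|\le q/2$. Working modulo $p$, put
\[
I=\{x:\ |x|\le q\},\qquad V=\{jq+\varepsilon:\ |j|\le M,\ |\varepsilon|\le1\},
\]
and let $A=I\cup V$ and $Z=\{1,-1,q,-q\}$. For large $p$ we have $\sqrt p\le|A|\le9\sqrt p$ and $|Z|=4$. Clearly $A=-A$.

We claim that, for each $b\in A$, at least three of the four points $b\pm1$, $b\pm q$ lie in $A$. If $b\in I$, then both of $b\pm1$ lie in $A$, since $\pm(q+1)\in V$, and at least one of $b\pm q$ lies in $I$. If $b=jq+\varepsilon$ with $|j|<M$, then both of $b\pm q$ and at least one of $b\pm1$ lie in $V$. Finally, if $b=\pm Mq+\varepsilon$, then $b\in I$ by the choice of $M$, and we are in the first case. This proves the claim.

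As $A=-A$, it follows that $z-b\in A$ for at least three $z\in Z$. Thus \eqref{majority} holds with $d=n-3$, while $|Z|=4=2n-2d-2$.
\end{proof}

For the second example, $A$ is a union of two arcs of total density just below $1/2$, and $Z$ is a random set with a slight bias. The point is that a trigonometric polynomial of mean zero can be positive on more than half of the circle.

\begin{proof}[Proof of Theorem~\ref{dense}]
Put
\[
\kappa=\min(\lambda,1-\lambda),\qquad\beta=\kappa/300,\qquad\zeta=(1-\lambda)(1-2\beta),
\]
and note that $\min(\zeta,1-\zeta)\ge\kappa/2$. Let $\Omega\subset\mathbb R/\Z$ be the union of the arc $[1/24,7/24]$ and its negative. Then $\Omega$ has measure $1/2$, and
\[
\int_\Omega\cos2\pi x\,dx=\frac1{\sqrt2\,\pi},\qquad\int_\Omega\cos4\pi x\,dx=-\frac1{2\pi}.
\]
Define
\[
g(x)=\zeta+\frac\kappa{22}\big(\sqrt2\,\pi\cos2\pi x+2\pi\cos4\pi x\big).
\]
Since $\sqrt2\,\pi+2\pi<11$, we have $0\le g\le1$. As $\Omega$ is symmetric,
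\[
\int_\Omega g(x+y)\,dx=\frac\zeta2+\frac\kappa{22}(\cos2\pi y-\cos4\pi y).
\]
The last bracket is a concave function of $\cos2\pi y$, so its minimum on $\Omega$ is attained at $y=1/24$ or $y=7/24$. At both of these points it exceeds $1/11$. Hence
\begin{equation}\label{bias}
\int_\Omega g(x+y)\,dx\ge\frac\zeta2+\frac\kappa{242}\ge\frac\zeta2+1.2\beta\qquad\text{for all }y\in\Omega .
\end{equation}

Let $A_0=\{a\in\Z_p:\ a/p\in\Omega\}$, so that $|A_0|=p/2+O(1)$. Form $Z$ by including each $z\in\Z_p$ independently with probability $g(z/p)$. The expected sizes of $Z$ and of the sets $Z\cap(A_0+b)$ are within $O(1)$ of $p$ times the corresponding integrals. By Hoeffding's inequality, with probability tending to $1$ all of these sizes are within $p^{2/3}$ of their expectations. So, by \eqref{bias}, we may fix $Z$ with
\[
|Z|=\zeta p+o(p)\qquad\text{and}\qquad|Z\cap(A_0+b)|\ge(\zeta/2+1.2\beta)p-o(p)\quad\text{for all }b\in A_0 .
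\]

Let $n$ be the greatest integer less than $(1-\beta)p/2$, let $A$ be any subset of $A_0$ of size $n$, and let $d=\lfloor\lambda n\rfloor$. Passing from $A_0$ to $A$ removes $\beta p/2+O(1)$ points, so
\[
|Z\cap(A+b)|\ge(\zeta/2+0.7\beta)p-o(p)\qquad\text{for all }b\in A .
\]
On the other hand,
\[
n-d=\Big(\frac\zeta2+\frac{(1-\lambda)\beta}2\Big)p+O(1).
\]
Thus \eqref{majority} holds for large $p$, and $|Z|=2n-2d-(1-\lambda)\beta p+o(p)$. The theorem follows.
\end{proof}

\section{Open Problems and Conjectures}

The most obvious problem is to close the remaining gap for $m(p)$. The loss in our argument comes from one place: the diameters grow by a constant factor in each of about $\log n$ rounds, and Lemma~\ref{rect} charges every generator for this growth. We expect that the upper bound is the truth.

\vspace{5pt}
{\bf Conjecture 1.} {\em There is a constant $c>0$ such that every set $A\subset\Z_p$ with $|A|+u(A)\le c(\log p)^2$ is rectifiable. In particular, $m(p)$ has order $(\log p)^2$.}

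\vspace{5pt}
One can also ask about longer sums. A set with no unique sum has no unique sum of $h$ terms for any $h\ge2$, so Bedert's construction still gives an upper bound. However, the relations that arise are longer, and Claims~B and~C do not apply to them as they stand.

\vspace{5pt}
{\bf Question 2.} {\em For fixed $h\ge3$, must a non-empty subset of $\Z_p$ with no unique sum of $h$ terms have size at least $(\log p)^{2-o(1)}$?}

\vspace{5pt}
Finally, the bound \eqref{EH} holds for $d=o(n)$, by~\cite{BLT}, but Theorems~\ref{sparse} and~\ref{dense} show that it fails in two quite different ranges. It would be interesting to know where the boundary lies.

\vspace{5pt}
{\bf Question 3.} {\em Given $0<\lambda<1$, what is the supremum of the $\delta$ such that $|A+_{\cF}A|\ge2n-2d-1$ whenever $A\subset\Z_p$ has sufficiently large size $n\le\delta p$ and $\cF$ has degree $d\le\lambda n$?}

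\end{document}
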